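\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbf{1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ot}{\otimes}
\newcommand{\SBim}{\mathbb{S}\mathrm{Bim}}
\newcommand{\KC}{\mathcal{K}}
\newcommand{\Kbar}{\overline{\mathcal{K}}}
\newcommand{\DC}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\VC}{\mathcal{V}}
\newcommand{\PB}{\mathbf{P}}
\newcommand{\QB}{\mathbf{Q}}
\newcommand{\LB}{\mathbf{L}}
\newcommand{\UB}{\mathbf{U}}
\newcommand{\rb}{\mathbf{r}}
\newcommand{\cb}{\mathbf{c}}
\newcommand{\xb}{\mathbf{x}}
\newcommand{\la}{\lambda}
\newcommand{\un}{\underline}
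\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\HT}{\mathrm{HT}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\RHOM}{RHOM}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Schu}{Schu}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\mul}{mul}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\cupp}{\mathrm{cup}}
\newcommand{\capp}{\mathrm{cap}}

\begin{document}

\begin{abstract}
Elias and Hogancamp diagonalized the full twist Rouquier complex in type $A$, and conjectured that this can be done for every finite Coxeter group. We show that their conjecture holds if and only if the group has no component of type $H_3$, $H_4$, $E_7$ or $E_8$. More precisely, a two-sided cell has an eigenmap exactly when it is not exceptional. Our diagonalizations are tight, as they had conjectured in type $A$.
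\end{abstract}

\title{Diagonalization of full twists for finite Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we determine the finite Coxeter groups whose full twist is categorically diagonalizable. The eigenmaps come from a single construction, valid in every type, which turns an alternating polynomial in two sets of variables into a chain map. It misses a short list of cells, and for those cells we prove that there is no eigenmap.

\subsection{Categorical linear algebra}

Let $W$ be a finite Coxeter group with longest element $w_0$, and let $\SBim$ be its category of Soergel bimodules over $\RR$. Let $\HT$ be the Rouquier complex of $w_0$, and let $\FT=\HT\ot\HT$. For a two-sided cell $\la$, let $\rb(\la)$ be the value of Lusztig's $\mathbf a$-function, and put
\[
\cb(\la)=\rb(w_0\la),\qquad \xb(\la)=\cb(\la)-\rb(\la),\qquad \Sigma_\la=\one(2\xb(\la))[-2\cb(\la)].
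\]
Cells are ordered so that $\{w_0\}$ is the lowest. Following \cite{EH2}, a map $\alpha\colon\Sigma_\la\to\FT$ is a \emph{$\la$-equivalence} if, for each $w\in\la$, the complex $\Cone(\alpha)\ot B_w$ is homotopy equivalent to a complex in cells $<\la$.

A \emph{scalar object} is a finite sum of shifts of $\one$. An \emph{idempotent decomposition of identity} is a family of nonzero complexes $\PB_i\in\KC^-(\SBim)$, indexed by a finite poset, such that $\PB_i\ot\PB_j\simeq\delta_{ij}\PB_i$ and $\one$ is equivalent to $\bigoplus\PB_i$ with a triangular twisted differential. A \emph{diagonalization} of $\FT$ \cite{EH1} consists of such a family together with maps $\alpha_i$ from scalar objects to $\FT$, satisfying $\Cone(\alpha_i)\ot\PB_i\simeq0\simeq\PB_i\ot\Cone(\alpha_i)$.

The main theorem of \cite{EH2} is a diagonalization for $W=S_n$, with one map $\Sigma_\la\to\FT$ for each cell. Conjecture 1.17 of that paper predicts the same for all $W$.

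\subsection{The main theorem}

Each cell $\la$ has a special representation $E_\la$. The cell is \emph{ordinary} if $E_\la\ot\sgn$ is special, and \emph{exceptional} otherwise. A cell in a product of groups is exceptional when one of its factors is. The irreducible groups have six exceptional cells in all (see \cite{Lus3} and \cite[\S2.3]{Mar}):
\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
W&H_3&H_4&E_7&E_8\\ \hline
(\rb,\cb)&(3,3)&(3,18),\ (18,3)&(11,11)&(11,26),\ (26,11)\\
\ell(w_0)&15&60&63&120
\end{array}
\end{equation}

\begin{theorem}\label{thm:eigen}
Let $\la$ be a two-sided cell of a finite Coxeter group. A $\la$-equivalence exists if and only if $\la$ is ordinary.
\end{theorem}

\begin{theorem}\label{thm:main}
For every finite Coxeter group $W$ there is an idempotent decomposition of identity $\{\PB_\la\}$ indexed by the poset of two-sided cells. The complex $\PB_\la$ lies in cells $\le\la$, annihilates the cells $\not\ge\la$, and commutes with every object of $\KC^-(\SBim)$.
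\begin{enumerate}
\item Suppose that $W$ has no component of type $H_3$, $H_4$, $E_7$ or $E_8$. Then there are $\la$-equivalences $\alpha_\la$ such that $\{(\PB_\la,\alpha_\la)\}$ is a diagonalization of $\FT$, with the following further properties.
\begin{enumerate}
\item It is tight: if $\SBim$ acts on an additive category $\VC$ and $M\in\KC^-(\VC)$, then $\Cone(\alpha_\la)\ot M\simeq0$ if and only if $\PB_\la\ot M\simeq M$.
\item The map $\alpha_\la$ is not a $\mu$-equivalence for any $\mu\ne\la$.
\item The product $\bigotimes_\la\Cone(\alpha_\la)$ is contractible in every order, and no factor can be omitted.
\end{enumerate}
\item Suppose that $W$ has such a component. Then no finite tensor product of cones of maps from scalar objects to $\FT$ is contractible, and $\FT$ has no diagonalization.
\end{enumerate}
\end{theorem}

For $W=S_n$, properties (a)--(c) are Conjectures 1.14--1.16 of \cite{EH2}. (We use the geometric representation. Passing to the permutation representation is an extension of scalars.) Along the way we prove \cite[Conjecture 4.30]{EH2}, that the half twist is twist-like and sharp, for all $W$.

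\begin{remark}
We leave two questions open. The first is whether our eigenmaps are obstruction-free in the sense of \cite{EH1}. This is requested in \cite[Conjecture 4.32]{EH2}, but our diagonalization does not need it. The second is whether $\FT^{\ot2}$ is diagonalizable in the types \eqref{eq:table}.
\end{remark}

\subsection{Constructing $\la$-equivalences}

The eigenmaps of \cite{EH2} are extracted from a computation of torus link homology. We avoid computing $\Hom(\one,\FT)$. Instead we construct a complex $\QB$, the derived end of the objects $X\ot X^\vee$, which carries an action of $\Sym(V\oplus V^*)$, where $V$ is the geometric representation. It has a unit $u\colon\one\to\QB$, and Serre duality provides a map $\gamma\colon\QB\to\FT$. A polynomial $p$ therefore gives a chain map
\begin{equation}\label{eq:alpha}
\alpha(p)=\gamma\circ p\circ u .
\end{equation}

Take $p=fg$, with $f\in\Sym^{\rb(\la)}V$ and $g\in\Sym^{\cb(\la)}V^*$. The effect of $\alpha(fg)$ on the cell $\la$ factors through a cell module for $W$. The maps $f\circ u$ fill out the constituent $E_\la$, while the maps $\gamma\circ g$ detect the constituent $E_{w_0\la}\ot\sgn$. These two constituents coincide exactly when $\la$ is ordinary.

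The negative result is more elementary. In the types \eqref{eq:table}, conjugating a $\la$-equivalence by the half twist shows that $\xb(\la)\equiv\ell(w_0)$ modulo $2$. The six exceptional cells violate this congruence.

\subsection{Relation to other work}

Besides type $A$, the paper \cite{EH2} announces the dihedral case. Cataltepe \cite{Cat} has studied categorified symmetrizers in type $B$, leaving diagonalization to future work.

The closest results in general type are those of Mazorchuk on category $\mathcal O$. For Weyl groups, the bounds in Theorem \ref{thm:sharp} correspond to the projective dimensions computed in \cite{Maz2}; see also \cite{BFO}. In \cite{Maz7} he constructs, for each distinguished involution, a natural transformation from the Serre functor of $D^b(\mathcal O_0)$ to a shift of the identity. These transformations are not required to come from maps of complexes of Soergel bimodules, so they do not conflict with Theorem \ref{thm:eigen}.

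Several of our tools are known, and we include proofs in order to have them in the required form and generality. Conjugation by twists is treated in \cite{EH3} for groups without a parabolic subgroup $H_3$. The relation between the full twist and Serre duality is due to \cite{BBM,MS,GHMN,HL}. The wall-crossing construction in \S\ref{sec:mono} and Lemma \ref{lem:V} are a version of Makisumi's Koszul duality \cite{Mak}, which follows \cite{BY}. The use of curved complexes for this purpose comes from \cite{AMRW,GH} and from work of Hogancamp and Makisumi. Building idempotents from resolutions is in the spirit of \cite{Hog}.

The complex $\QB$ is modelled on the Harish-Chandra transform of the Springer sheaf \cite{BT,BITV}, and on the role of the Procesi bundle in \cite{GNR}. In type $A$, maps to the full twist were described by means of alternating polynomials in \cite{GH}.

\subsection{Structure of the paper}

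In \S\ref{sec:back} we collect the results that we quote. In \S\ref{sec:twists} we study the action of twists on cells, and rule out eigenmaps for exceptional cells. In \S\ref{sec:mono} we prove a nonvanishing statement for the action of $\Sym(V^*)$. In \S\ref{sec:eigen} we construct the eigenmaps, which completes the proof of Theorem \ref{thm:eigen}. Theorem \ref{thm:main} is proven in \S\ref{sec:diag}, and \S\ref{sec:ex} contains examples.

\section{Soergel bimodules and cells}\label{sec:back}

This section is review. Our conventions are those of \cite{EH2}, and \cite{EMTW} is a general reference.

\subsection{Notation}

Let $R=\Sym(V)$, with $V$ in degree $2$, and let $S=\Sym(V^*)$. Let $x_i$ and $y_i$ be dual bases of $V$ and $V^*$. We write $R_k=\Sym^kV$ and $S_k=\Sym^kV^*$. Put $\KC=\KC^b(\SBim)$ and $\ip1=(1)[-1]$. We often omit the symbol $\ot$. Maps of degree zero are denoted $\Hom$, while $\HOM$ is the graded space of all maps, or the bigraded Hom complex.

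The spaces $\HOM(X,Y)$ in $\SBim$ are free right $R$-modules, with ranks given by Soergel's Hom formula. By \cite{EW1}, the class of $B_w$ is the Kazhdan--Lusztig element $b_w$, and
\begin{equation}\label{eq:mixed}
\Hom(B_z(j),B_w(k))=0\ \text{ for }k<j,\qquad \Hom(B_z,B_w)=\delta_{zw}\RR .
\end{equation}
Applying $-\ot_R\RR$ to all Hom spaces gives a category equivalent to that of Soergel modules \cite[\S1]{Ric}. Its bounded homotopy category is denoted $\Kbar$. The category $\KC$ acts on $\Kbar$ on the left.

Let $m_w(X)_j$ be the multiplicity space of $B_w(j)$ in $X$, that is, $\Hom(B_w(j),X)$ modulo the radical. For a complex $X$ let $h_w(X)$ be the cohomology of $m_w(X)$, and let $h=\bigoplus_w h_w$. Thus $h$ is a cohomological functor which records the summands of the minimal complex. A summand $B_w(j)$ in homological degree $i$ has \emph{shift} $j$ and \emph{perverse degree} $i-j$. A complex is \emph{linear} if all its summands have perverse degree $0$, and \emph{perverse} if its minimal complex is linear.

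The relative hard Lefschetz theorem \cite{EW2} says that, for $\rho\in V$ dominant regular and $j\geq0$, multiplication by $\rho^j$ in the middle induces an isomorphism
\begin{equation}\label{eq:HL}
m_z(B_wB_{w'})_j\xrightarrow{\ \sim\ }m_z(B_wB_{w'})_{-j}.
\end{equation}

The category $\SBim$ is pivotal. We write $X^\vee$ for the biadjoint of $X$, with maps $\cupp_X\colon\one\to XX^\vee$ and $\capp_X\colon XX^\vee\to\one$. We always specialize the Hecke algebra to $\RR[W]$ by
\begin{equation}\label{eq:sp}
v\mapsto1,\qquad b_s\mapsto1-s .
\end{equation}
With this convention, if $f\in R$ acts in the middle of $XX^\vee$, then
\begin{equation}\label{eq:circle}
\capp_X\circ f\circ\cupp_X=[X]\cdot f .
\end{equation}
Indeed, this is the usual circle relation when $X=B_s$, and both sides are additive and multiplicative in $X$.

\subsection{Rouquier complexes}

We have $F_s=(\un{B_s}\to R(1))$ and $F_s^{-1}=(R(-1)\to\un{B_s})$. These are quasi-isomorphic to shifts of the twisted bimodule $R_s$. If $sw<w$ then $B_sB_w\cong B_w(1)\oplus B_w(-1)$ and $F_s^{\pm1}B_w\simeq B_w(\mp1)$. If $sw>w$ then $F_s^{\pm1}B_w$ is linear. In particular, tensoring with $F_s^{-1}$ preserves the property of lying in perverse degrees $\le0$.

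Let $F_w$ be the minimal Rouquier complex of the positive lift of $w$, and let $\nabla_w=F_{w^{-1}}^{-1}$. Both are linear \cite{EW1}. There are maps $F_w\to B_w\to\nabla_w$ whose cones are built from the $B_z$ with $z<w$ in the Bruhat order. By \cite{LW},
\begin{equation}\label{eq:orth}
\HOM(F_z,\nabla_w)\simeq\delta_{zw}R,
\end{equation}
and the composite above is a generator when $z=w$.

\begin{lemma}\label{lem:dev}
Every $X\in\Kbar$ is an iterated extension of the objects $\nabla_w\ot_\RR\HOM(F_w,X)$.
\end{lemma}

\begin{proof}
Take $w$ minimal such that $\HOM(F_w,X)$ is not acyclic. Then $\HOM(B_z,X)$ is acyclic for $z<w$, so $\HOM(\nabla_w,X)\to\HOM(F_w,X)$ is a quasi-isomorphism. Replace $X$ by the cone of the evaluation map $\nabla_w\ot\HOM(\nabla_w,X)\to X$. By \eqref{eq:orth}, this kills $\HOM(F_w,X)$ and leaves the other $\HOM(F_z,X)$ unchanged. Repeat until all of them vanish, at which point $X\simeq0$.
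\end{proof}

\subsection{Cells}

Let $\SBim_{\le\la}$ be the tensor ideal of objects in cells $\le\la$, and let $I_{\le\la}$ be the ideal of maps factoring through such objects. We use the same notation with $<\la$. When $\la$ is fixed we write $r=\rb(\la)$ and $c=\cb(\la)$. The following facts are consequences of \cite[Chapters 14--15]{Lus2}; see \cite[\S4]{EH2}.
\begin{enumerate}
\item[(C1)] If $\mu<\la$ then $\cb(\mu)<\cb(\la)$. Distinct right cells in $\la$ are incomparable, and each contains exactly one distinguished involution.
\item[(C2)] If $z\in\la$ and $B_z(j)$ is a summand of $B_wB_{w'}$, then $|j|\le r$. Equality forces $w\sim_Rz$.
\item[(C3)] Let $w,d\in\la$ with $d$ distinguished. The part of $B_dB_w$ in cell $\la$ and shift $\pm r$ is $B_w(\pm r)$ if $w\sim_Rd$, and is zero otherwise. The symmetric statement holds for $B_wB_d$. If $w\sim_Rd$, then $B_d(\pm r)$ occurs once in $B_wB_w^\vee$.
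\item[(C4)] For $z\in\la$ and $j\le r$, the spaces $\Hom(\one,B_z(j))$ and $\Hom(B_z(-j),\one)$ vanish unless $j=r$ and $z$ is distinguished. In that case each is spanned by one \emph{dot} map, which is not in $I_{<\la}$.
\item[(C5)] Summands of $\HT$ in cell $\la$ occur only in homological degrees $\ge c$.
\end{enumerate}
By a theorem of Mathas \cite{Mat}, there is an involution $\Schu$ of $\la$ such that, modulo lower cells,
\begin{equation}\label{eq:mathas}
[\HT]\,b_w\equiv(-1)^cv^{c-r}b_{\Schu(w)}\qquad(w\in\la).
\end{equation}

Through \eqref{eq:sp}, each right cell carries a representation of $W$. Let $\Irr_\la$ be the set of irreducible constituents of the right cells in $\la$. For instance $\Irr_{\{w_0\}}=\{\sgn\}$. All irreducible representations of $W$ are defined over $\RR$, and so are self-dual. We use the following facts; see \cite[Chapters 4, 5 and 12]{Lus1}, \cite[\S6.5]{GP}, and \cite[\S5]{Mar} for the noncrystallographic types.
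\begin{enumerate}
\item[(S1)] The sets $\Irr_\la$ partition $\Irr W$, and $\Irr_{w_0\la}=\Irr_\la\ot\sgn$. If $E\in\Irr_\la$, then the $b_w$ with $w\in\la$ span $\End_\RR(E)$.
\item[(S2)] Exactly one member of $\Irr_\la$ occurs in $R_r$, namely the special representation $E_\la$. It has multiplicity one in each right cell in $\la$.
\end{enumerate}

\section{Twists}\label{sec:twists}

The goal of this section is to compute the action of $\FT$ on each cell, and to prove the negative half of Theorem \ref{thm:eigen}.

\subsection{Conjugation by twists}

Let $X^{w_0}$ denote $X$ with both actions of $R$ twisted by $w_0$.

\begin{prop}\label{prop:conj}
There are isomorphisms $\HT\,X\,\HT^{-1}\cong X^{w_0}$ and $\FT\,X\cong X\,\FT$, natural in $X\in\KC$ and compatible with shifts.
\end{prop}

\begin{proof}
The space $\Hom(\one\ip1,F_s)$ is spanned by one map $\iota_s$, and $\Cone(\iota_s)\simeq B_s$. Conjugation by $\HT$ takes $F_s$ to $F_{w_0sw_0}$, so it takes $B_s$ to $B_{w_0sw_0}$. Hence, for each $X\in\SBim$, the complex $C(X)=\HT\,X\,\HT^{-1}$ is the sum of a bimodule in degree $0$ and a contractible complex. The truncation maps $C(X)\leftarrow\tau_{\le0}C(X)\to H^0C(X)$ are therefore homotopy equivalences of complexes of Soergel bimodules. Since $\HT$ is quasi-isomorphic to a shift of $R_{w_0}$, we have $H^0C(X)\cong X^{w_0}$. All these maps are strictly natural in $X$, so they extend to bounded complexes by totalization. Conjugating twice gives the second isomorphism.
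\end{proof}

\subsection{Bounding the action of the twists}

Let $\KC_\la=\KC^b(\SBim_{\le\la}/I_{<\la})$, on which $\KC$ acts. By \eqref{eq:mixed}, the summands of shift $\ge n$ in a complex $Y$ form a subcomplex $Y_{\ge n}$. If $Y$ is minimal, then $Y_{\ge n}/Y_{\ge n+1}$ has zero differential.

\begin{theorem}\label{thm:sharp}
Let $w\in\la$. The minimal complex of $\HT\,B_w$ ends in degree $c$ with the term $B_{\Schu(w)}(c-r)$. That of $\FT\,B_w$ ends in degree $2c$ with the term $B_w(2c-2r)$. All other terms of these complexes are in cells $<\la$.
\end{theorem}

\begin{proof}
We first work in $\KC_\la$, with the autoequivalence $G=\HT(r-c)\ot-$. Let $\KC_\la^{\ge n}$ and $\KC_\la^{\le n}$ consist of the objects whose minimal complexes have all shifts $\ge n$, respectively $\le n$. By \eqref{eq:mixed} and the inclusions $Y_{\ge1}\to Y$, the right orthogonal of $\KC_\la^{\ge1}$ is $\KC_\la^{\le0}$.

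A summand $B_z(i)$ of $\HT$ sits in degree $i$. It contributes to $GB_w$ only if $z$ is in a cell $\ge\la$, and then $i\ge c$ by (C1) and (C5). By (C2), all shifts in $GB_w$ are $\ge0$, and shift $0$ occurs only in degree $c$. Now \eqref{eq:mathas} shows that the part of shift $0$ is $B_{\Schu(w)}[-c]$. Filtering an arbitrary minimal complex by shifts, we see that $G$ preserves its lowest shift. Thus $G(\KC_\la^{\ge1})=\KC_\la^{\ge1}$, and so $G$ preserves $\KC_\la^{\le0}$. It follows that $GB_w\cong B_{\Schu(w)}[-c]$.

Next we use induction on $\la$ to control the lower cells. Let $n\ge c$ be the last degree of the minimal complex of $\HT\,B_w$ in $\KC$, and suppose that this term has a summand $B$ in a cell $\mu<\la$. Its inclusion is nonzero in $\KC$, so $\Hom(\HT^{-1}B,B_w[n])\ne0$. By induction and the duality which exchanges $F_s$ with $F_s^{-1}$, the complex $\HT^{-1}B$ lives in degrees $\ge-\cb(\mu)$. Hence $n\le\cb(\mu)<c$, a contradiction. This proves the statement for $\HT$. Applying it twice, and using (C1), gives the statement for $\FT$.
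\end{proof}

\subsection{Recognizing $\la$-equivalences}

By Theorem \ref{thm:sharp}, $\FT\,B_w\cong\Sigma_\la B_w$ in $\KC_\la$. For $\alpha\colon\Sigma_\la\to\FT$, the map $\alpha\ot B_w$ is thus either invertible or zero in $\KC_\la$. If the source of $\alpha$ is any other shift of $\one$, then $\alpha\ot B_w$ induces zero on $h$ in $\KC_\la$, for degree reasons.

\begin{lemma}\label{lem:one}
If $\alpha\ot B_w$ is invertible in $\KC_\la$ for one $w\in\la$, then $\alpha$ is a $\la$-equivalence.
\end{lemma}

\begin{proof}
Invertibility passes from $B_w$ to the summands of $B_wB_s$. Let $B_z$ be a summand of $B_sB_w$ with $z\in\la$ and $z\ne w$, so that $sz<z$. Modulo $I_{<\la}$ we have $\Hom(B_sB_z,B_w)\cong\Hom(B_z,B_sB_w)\ne0$, so there is a nonzero map $\phi\colon B_z(\pm1)\to B_w$. Then $(\FT\ot\phi)\circ(\alpha\ot B_z)=(\alpha\ot B_w)\circ\phi\ne0$, so $\alpha\ot B_z$ is nonzero, hence invertible. These two kinds of steps connect the cell.
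\end{proof}

Fixing $w$ and an isomorphism $\FT\,B_w\cong\Sigma_\la B_w$, we obtain a linear functional $e_\la$ on $\Hom(\Sigma_\la,\FT)$ which is nonzero precisely on the $\la$-equivalences.

\begin{lemma}\label{lem:nonzero}
Let $\alpha$ be a map from a scalar object to $\FT$, no component of which is a $\la$-equivalence. If $Y\in\KC_\la$ is nonzero, then so is $\Cone(\alpha)\ot Y$.
\end{lemma}

\begin{proof}
Take $Y$ minimal, with lowest shift $n$, and let $\phi\colon Y\to Y'=Y/Y_{\ge n+1}$. Comparing shifts, we see that $h(\FT\ot\phi)$ is onto the nonzero space $h(\FT\,Y')$. But $Y'$ has zero differential, so $h(\alpha\ot Y')=0$. By naturality $h(\FT\ot\phi)\circ h(\alpha\ot Y)=0$, so $\alpha\ot Y$ is not invertible.
\end{proof}

\subsection{Exceptional cells}

\begin{prop}\label{prop:no}
If $\la$ is exceptional, then there is no $\la$-equivalence.
\end{prop}

\begin{proof}
For a product of groups, $\HOM(\one,\FT)$ is the tensor product of the corresponding complexes for the factors. An external product of maps is a $\la$-equivalence only if each factor is an equivalence for its own cell. By the K\"unneth formula and the linearity of $e_\la$, we may therefore assume that $W$ is one of the groups in \eqref{eq:table}. Then $w_0=-1$, and all simple reflections are conjugate. We show that any cell $\mu\ne\{w_0\}$ with $e_\mu\ne0$ satisfies $\xb(\mu)\equiv\ell(w_0)$ modulo $2$.

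Since $\Hom(\one\ip1,F_s)=\RR\iota_s$, we can rescale the isomorphism $\theta_s\colon F_s\FT\to\FT\,F_s$ so that it carries $\iota_s\ot\FT$ to $\FT\ot\iota_s$. For $\alpha\colon\Sigma_\mu\to\FT$, define $\psi_s(\alpha)\colon\Sigma_\mu\to\FT$ by
\[
\psi_s(\alpha)\ot F_s=\theta_s\circ(F_s\ot\alpha).
\]
Precomposing with $\iota_s$ gives $(\psi_s(\alpha)-\alpha)\ot\iota_s=0$.

There is some $w\in\mu$ with $sw>w$. Otherwise $s$, and hence every reflection, would act by $-1$ on the cell modules in $\mu$, forcing $\mu=\{w_0\}$. For this $w$ the complex $F_sB_w$ is minimal, so $\iota_s\ot B_w\ne0$ in $\KC_\mu$. If $\psi_s(\alpha)-\alpha$ were a $\mu$-equivalence, then it would be invertible on $F_sB_w\in\KC_\mu$, and its tensor product with $\iota_s\ot B_w$ would be nonzero. Therefore
\begin{equation}\label{eq:inv}
e_\mu(\psi_s(\alpha))=e_\mu(\alpha).
\end{equation}

Let $\psi$ be the composite of the $\psi_s$ along a reduced expression of $w_0$. By Proposition \ref{prop:conj}, $\psi(\alpha)$ is obtained from $\alpha^{w_0}$ by means of isomorphisms $\one^{w_0}\cong\one$ and $\FT^{w_0}\cong\FT$ which are independent of $\alpha$ and $\mu$. Such isomorphisms are unique up to scalars. Both $\one$ and $\FT$ are concentrated in even internal degrees, and $w_0=-1$, so one choice is multiplication by $(-1)^k$ in internal degree $2k$. Since $\alpha$ has internal degree $-2\xb(\mu)$, we find that
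\[
\psi(\alpha)=a\,(-1)^{\xb(\mu)}\alpha
\]
for a constant $a$ independent of $\mu$. By \eqref{eq:inv}, $e_\mu\ne0$ implies $a=(-1)^{\xb(\mu)}$. The cell $\{1\}$ has $\xb=\ell(w_0)$, and the inclusion of the last term of $\FT$ is an equivalence for it. So $a=(-1)^{\ell(w_0)}$. This proves the congruence, which fails for every cell in \eqref{eq:table}.
\end{proof}

\section{Monodromy and wall-crossing}\label{sec:mono}

In this section we introduce the action of $S$, and prove that $S_{\cb(\la)}$ acts nontrivially on the cell $\la$.

\subsection{Cohomology operators}\label{subsec:ops}

We recall a construction of Eisenbud \cite[\S1]{Eis}. Let $\CC$ be a graded additive category which is linear over $\Sym(V)$, with free Hom spaces, and write $z_i$ for the action of $x_i$. Let $\overline\CC=\CC/(z_i)$. Given a complex $X$ over $\overline\CC$, lift its differential to a map $D$ in $\CC$, and write $D^2=\sum z_i\tilde y_i$. The reductions $y_i$ of the $\tilde y_i$ are chain maps $X\to X(-2)[2]$. If $\phi$ lifts a chain map, then $D\phi-\phi D=\sum z_ik_i$, and $k_i$ is a homotopy between $y_i\phi$ and $\phi y_i$. So the $y_i$ are well defined and natural, and $S$ acts on the identity functor of $\KC^b(\overline\CC)$. Applying a functor to the equation for $D^2$ gives the following.
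\begin{enumerate}
\item[(O)] Let $G$ be an additive functor from $\CC$ to bounded complexes over a second such category $\CC'$. Suppose that $G$ carries the action of each $x\in V$ to that of $w(x)$, for some fixed $w\in W$. Then the induced functor $\KC^b(\overline\CC)\to\KC^b(\overline{\CC'})$ carries the action of $g\in S$ to that of $w(g)$.
\end{enumerate}
In particular $S$ acts on $\Kbar$. Only the next statement is needed from the rest of this section.

\begin{prop}\label{prop:mono}
Let $d\in\la$ be distinguished. There are $X\in\Kbar$ and $g\in S_c$ such that $g$ acts on $B_dX$ by a nonzero map.
\end{prop}

\subsection{Curved complexes}

A \emph{curved complex} is a bounded graded object $X$ of $\SBim$, with commuting maps $D\colon X\to X[1]$ and $y_i\colon X\to X\ip{-2}$, such that $D^2=\sum x_iy_i$. Here $x_i$ is right multiplication. Morphisms must commute with $D$ and the $y_i$. A curved complex determines an object of $\Kbar$, whose cohomology operators are the given $y_i$. In particular $h(X)$ is defined. An ordinary complex is a curved complex with $y_i=0$.

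Fix $s$, and choose the basis so that $x=x_1$ is the simple root and the other $x_i$ are $s$-invariant. Let $y=y_1$. Define
\[
XT_s=X'\oplus X'',\qquad X'=(X\ot_{S^s}S)\ip{-1}\cong X\ip{-1}\oplus X\ip1,\qquad X''=XB_s .
\]
The ring $S$ acts on $X'$ through the second factor, and on $X''$ by the old action twisted by $s$. Write $x',y'$ for the new operators, and $x,y$ for those inherited from $X$. Thus $x'=x$ and $y'^2=y^2$ on $X'$, while $y'=-y$ on $X''$.

Let $p\colon X'\to X''$ send $m\ot g$ to $s(g)m\ot(x\ot1+1\ot x)$. Let $q\colon X''\to X'$ be the multiplication map $B_s\to R$, followed by $m\mapsto\frac12(y'-y)(m\ot1)$. Both maps are $S$-linear, and
\[
qp=x(y'-y),\qquad pq=(x+x')y'.
\]
Hence $(-D\oplus D)+p+q$ makes $XT_s$ a curved complex. This construction respects $S$-linear homotopies, and short exact sequences which split as sequences of bimodules. It commutes with tensoring on the left by a complex.

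\begin{lemma}\label{lem:exact}
If a curved complex $X$ is perverse, so is $XT_s$. If a morphism $\phi$ of perverse curved complexes has $h(\phi)=0$, then $h(\phi T_s)=0$.
\end{lemma}

\begin{proof}
The image of $B_wT_s$ in $\Kbar$ is $B_w(-1)\to B_wB_s\to B_w(1)$, with the differentials of $B_wF_s^{-1}$ and $B_wF_s$ up to scalars. This is linear if $ws>w$, and contractible if $ws<w$. A linear curved complex is filtered by homological degree, with subquotients which are sums of objects $B_w\ip n$. So $XT_s$ is perverse when $X$ is linear.

In general, decompose $X=\bigoplus X_k$ by perverse degree. Let $D_0$ and $D_1$ be the components of $D$ which raise the shift by $0$ and $1$. Then $D_0\colon X_k\to X_{k+1}$, while the rest of $D$, and the $y_i$, do not raise the perverse degree. As $D^2$ raises shifts by at least $2$, we have $D_0^2=0$ and $D_0D_1+D_1D_0=0$. So the summands
\[
X_{<k}\oplus(X_k\cap\operatorname{im}D_0)\ \subset\ X_{<k}\oplus(X_k\cap\ker D_0)
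\]
form a filtration by curved subcomplexes, which is preserved by morphisms.

The subquotients are of two kinds. Those of the first kind lie in one perverse degree $k$, with multiplicity spaces given by the corresponding part of $h(X)$. Those of the second kind lie in two adjacent perverse degrees, which are identified by $D_0$. On these, $D_0^{-1}$ is $S$-linear and $DD_0^{-1}+D_0^{-1}D$ is invertible, so they remain contractible after applying $T_s$.

If $X$ is perverse, then the only possibly nonzero subquotient of the first kind is a linear curved complex $X_{\mathrm{lin}}$. Thus $h(XT_s)\cong h(X_{\mathrm{lin}}T_s)$, naturally in $X$. A morphism of linear curved complexes is determined by its effect on $h$, so both claims follow.
\end{proof}

For an expression $\un w=(s_1,\dots,s_k)$, let $T_{\un w}=\one T_{s_1}\cdots T_{s_k}$. By the lemma, $ZT_{\un w}$ is perverse for every linear complex $Z\in\KC$. Since $XB_s$ never contains a shift of $\one$, the multiplicity space of $\one$ is
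\[
h_1(T_{\un w})=\RR\ot_{S^{s_1}}S\ot_{S^{s_2}}\cdots\ot_{S^{s_k}}S,
\]
which is a Bott--Samelson module over $S$. The class of $T_{\un w}$ is $(b_{s_1}\cdots b_{s_k})^\dagger$, where $\dagger$ is the ring involution of the Hecke algebra which fixes the standard basis and sends $v$ to $-v^{-1}$. Indeed $b_s^\dagger=b_s-v-v^{-1}$.

\begin{lemma}\label{lem:V}
The functor $h_1$ from $\Kbar$ to graded $S$-modules is fully faithful on the objects $T_{\un w}\ip n$.
\end{lemma}

\begin{proof}
Let $\phi\colon T\to T'$ be a nonzero map between two such objects, which we replace by their linear minimal complexes. Suppose that $h_1(\phi)=0$. In the last degree where $\phi$ is nonzero, its image consists of cycles. This gives a nonzero map $B_w\ip n\to T'$ with $w\ne1$. Choose $s$ with $sw<w$. Then $B_w$ is a summand of $B_sB_w(1)$, so $\Hom(B_w(1)\ip n,B_sT')\ne0$ by adjunction. This contradicts \eqref{eq:mixed}, as $B_sT'$ is perverse. So $h_1$ is faithful.

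For fullness we count dimensions. By \eqref{eq:orth}, the functors $\HOM(F_{w_0},-)$ and $\HOM(-,\nabla_{w_0})$ on $\Kbar$ send $B_{w_0}$ to $\RR$ and the other $B_w$ to zero. On perverse objects their cohomology therefore lies in perverse degree $0$. Put $z=w_0w^{-1}$. Since $F_zT'$ and $\nabla_zT$ are perverse, the same holds for
\[
\HOM(F_w,T')\simeq\HOM(F_{w_0},F_zT')\quad\text{and}\quad\HOM(T,\nabla_w)\simeq\HOM(\nabla_zT,\nabla_{w_0}).
\]
By Lemma \ref{lem:dev}, it holds for $\HOM(T,T')$.

So the dimension of $\bigoplus_n\Hom(T_{\un z},T_{\un w}\ip n)$ is the graded Euler characteristic of the Hom complex at $v=-1$. Let $b$ be the product of the $b_s$ along the reverse of $\un z$ followed by $\un w$, and let $\tau$ be the coefficient of the identity in the standard basis. By the Hom formula, this dimension is $\tau(b^\dagger)|_{v=-1}=\tau(b)|_{v=1}$. That is also the dimension of the space of maps between the two Bott--Samelson modules.
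\end{proof}

Hence for each $w$ there is a summand $T_w$ of some $T_{\un w}$ such that $h_1(T_w)$ is the indecomposable Soergel module attached to $w$. Comparing the decompositions on the two sides shows, by induction on length, that $[T_w]=b_w^\dagger$.

\begin{proof}[Proof of Proposition \ref{prop:mono}]
Suppose that $S_c$ acts by zero on every $B_dX$. For $g\in S_c$, let $g_{\mathrm{mid}}$ be the endomorphism of $T_{\un z\,\un w}$ obtained from the action of $g$ on $T_{\un z}$ by applying the functors $T_s$ along $\un w$. It acts on $h_1(T_{\un z\,\un w})$ as multiplication by $g$ in the middle. By Lemma \ref{lem:exact}, it acts by zero on $h(B_dT_{\un z\,\un w})$.

Let $w\in w_0\la$, and let $z\sim_Rw$ be distinguished. Since $\rb(w_0\la)=c$, we can apply (C3) and \eqref{eq:HL} to Soergel bimodules over $S$. They show that the identity of $B_w$ factors through middle multiplication by some $g\in S_c$ on $B_zB_w$. By Lemma \ref{lem:V}, the identity of $T_w$ factors through $g_{\mathrm{mid}}$, for reduced expressions $\un z$ and $\un w$. Thus $h(B_dT_w)=0$, and $b_db_w^\dagger=0$ for all $w\in w_0\la$.

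By (C3) and positivity, $b_d$ acts nontrivially on some $E\in\Irr_\la$. The element $b_w^\dagger$ acts on $E$ as $(-1)^{\ell(w)}b_w$ acts on $E\ot\sgn$. By (S1), these operators span $\End_\RR(E)$ as $w$ runs over $w_0\la$. This is a contradiction.
\end{proof}

\section{The eigenmaps}\label{sec:eigen}

In this section we construct the maps \eqref{eq:alpha} and evaluate them on cells.

\subsection{The diagonal}

Regard $\SBim$ as an $R$-linear category by right multiplication. A \emph{kernel} is a graded bifunctor $M(X,Y)$ on $\SBim$, contravariant in $X$ and covariant in $Y$, which takes values in finitely generated graded $R$-modules and is $R$-linear in each variable. The \emph{diagonal} kernel is $A(X,Y)=\HOM(X,Y)$. We also write $A$ for the graded endomorphism algebra of $\bigoplus B_w$, so that kernels are the same as finitely generated graded $A\ot_RA^{\mathrm{op}}$-modules. Let $\DC$ be their bounded derived category. The projective kernels are the sums of the
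\[
P_{U,U'}(X,Y)=\HOM(X,U)\ot_R\HOM(U',Y),
\]
and $\RHOM(P_{U,U'},M)=M(U,U')$. We allow $U,U',X,Y$ to be complexes, by totalization.

\begin{lemma}\label{lem:dev2}
Every $M\in\DC$ is an iterated extension of the objects $P_{\nabla_z,F_w}\ot^L_RM(F_z,\nabla_w)$. In particular $M$ has a finite projective resolution, and $A$ is an iterated extension of the $P_{\nabla_w,F_w}$.
\end{lemma}

\begin{proof}
By \eqref{eq:orth}, $P_{\nabla_z,F_w}(F_{z'},\nabla_{w'})$ is $R$ if $(z,w)=(z',w')$, and is zero otherwise. If $(z,w)$ is minimal in the product order with $M(F_z,\nabla_w)$ not acyclic, then $M(\nabla_z,F_w)\to M(F_z,\nabla_w)$ is a quasi-isomorphism. Now argue as in Lemma \ref{lem:dev}.
\end{proof}

The ring $A\ot_RA^{\mathrm{op}}$ is the quotient of $A\ot_\RR A^{\mathrm{op}}$ by the elements $z_i=x_i\ot1-1\ot x_i$. So \S\ref{subsec:ops} applies, and $R\ot S$ acts on the identity functor of $\DC$. We define three operations by their values on projectives:
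\[
Z\cdot P_{U,U'}=P_{ZU,U'}\quad(Z\in\KC),\qquad P_{U,U'}^!=P_{U',U},\qquad\mul(P_{U,U'})=UU'^\vee\in\KC .
\]
The first is $R\ot S$-linear by (O), and $(Z\cdot M)(X,Y)=M(Z^\vee X,Y)$. The second is the duality $M^!(X,Y)=\RHOM(M,P_{Y,X})$. It is $R$-linear, and transposing the equation for $D^2$ shows that it preserves the $y_i$ up to a common sign. The third satisfies
\begin{equation}\label{eq:mul}
\begin{gathered}
\mul(Z\cdot M)=Z\mul(M),\qquad\mul(M^!)=\mul(M)^\vee,\\
\Hom_\KC(\mul M,Z)=\Hom_\DC(M,Z\cdot A).
\end{gathered}
\end{equation}

Put $\LB=\mul(A)$ and $\QB=\mul(A^!)=\LB^\vee$. Both inherit an action of $R\ot S$, where $R$ acts by middle multiplication on each term. Let $\varepsilon\colon\LB\to\one$ correspond to the identity of $A$, and let $u\colon\one\to\QB$ be its dual.

For $X\in\SBim$, the identity of $X$ gives a map $P_{X,X}\to A$. Applying $\mul$ and dualizing, we get $\pi_X\colon\QB\to XX^\vee$, with $\pi_Xu=\cupp_X$. If $X$ is decomposed as a direct sum, then $\pi_X$ is the sum of the corresponding maps to the diagonal blocks of $XX^\vee$. Since $\bigoplus_wP_{B_w,B_w}$ surjects onto $A$, we may assume that $\QB$ lives in degrees $\ge0$, that $\QB^0=\bigoplus_wB_wB_w^\vee$, and that the $\pi_{B_w}$ are the projections.

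\begin{prop}\label{prop:serre}
There is an $R\ot S$-linear isomorphism $\QB\cong\FT\,\LB$.
\end{prop}

\begin{proof}
By \eqref{eq:orth}, $\HOM(\one,\FT^{-1})\simeq R$. Composition thus gives a natural map
\[
\HOM(Z,\FT^{-1})\to\HOM_R(\HOM(\one,Z),R)\qquad(Z\in\KC).
\]
It is a quasi-isomorphism for $Z=\one$. For $Z=\nabla_w$ with $w\ne1$ both sides are acyclic, since $\HOM(\nabla_w,\FT^{-1})\simeq\HOM(F_{w_0w},\nabla_{w_0})$. Hence it is a quasi-isomorphism for all $Z$. Taking $Z=Y^\vee X$ and using Proposition \ref{prop:conj}, we obtain Serre duality: the complex of kernels $\HOM(X,\FT^{-1}Y)$ has cohomology only in degree $0$, where it is $\HOM_R(\HOM(Y,X),R)$.

Consequently $P_{Y,\FT X}$ is naturally quasi-isomorphic to the kernel
\[
(U,U')\mapsto\HOM_R(\HOM(U',X),\HOM(U,Y)).
\]
Since $\HOM(-,X)$ is free over $R$, the usual formula for Hochschild cohomology with such coefficients gives
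\[
(\FT^{-1}\cdot A^!)(X,Y)=\RHOM(A,P_{Y,\FT X})\simeq\RHOM_A(\HOM(-,X),\HOM(-,Y)).
\]
The right side is $\HOM(X,Y)$, placed in degree $0$, naturally in $X$ and $Y$. So $A^!\cong\FT\cdot A$ in $\DC$. Every morphism in $\DC$ is $R\ot S$-linear. Now apply $\mul$.
\end{proof}

Let $\gamma=\FT\ot\varepsilon\colon\QB\to\FT$. This completes the definition of $\alpha(p)$ in \eqref{eq:alpha}. Note that $\Hom(\QB,\FT)\cong\Hom(\LB,\one)$ is the degree zero part of the center of $A$. This is $\RR$, by \eqref{eq:mixed} and because $\HOM(\one,B_w)\ne0$ for all $w$. So $\gamma$ spans $\Hom(\QB,\FT)$.

\subsection{The action of simple reflections}

\begin{prop}\label{prop:sigma}
For each $s$ there is an automorphism $\sigma_s$ of $\QB$ such that $\sigma_su=u$, $\sigma_s\circ p=s(p)\circ\sigma_s$ for $p\in R\ot S$, and
\begin{equation}\label{eq:sigma}
\pi_X\sigma_s=\pi_X-(X\ot\capp_{B_s}\ot X^\vee)\circ\pi_{XB_s}\qquad(X\in\SBim).
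\end{equation}
\end{prop}

\begin{proof}
Let $\DC_s$ be defined like $\DC$, except that right multiplication by $f$ on $Y$ must act as right multiplication by $s(f)$ on $X$. Its objects have finite projective resolutions, by the proof of Lemma \ref{lem:dev2}. Let $R$ act on $\DC_s$ through $X$. Define the action of $S$ by taking $z_i$ to be the difference of $x_i$ acting through $X$ and $s(x_i)$ acting through $Y$.

Put $F=F_s^{-1}$. The exact sequence $0\to R(-1)\to B_s\to R_s(1)\to0$ shows that $\HOM(X,YF)$ has cohomology only in degree $0$, and that this cohomology $C(X,Y)$ embeds in $\HOM(X,YR_s(1))$. Hence $C\in\DC_s$. Tensoring over $A$ with a resolution of $C$ gives two functors from $\DC$ to $\DC_s$:
\[
G=C\ot^L_A-,\qquad G'=-\ot_A^LC.
\]
In $P_{U,U'}$, they replace $\HOM(-,U)$ by $C(-,U)\simeq\HOM(-,UF)$, respectively $\HOM(U',-)$ by $C(U',-)\simeq\HOM(U'F^{-1},-)$. As $F$ is invertible, both are fully faithful. By (O), $G'$ is $R\ot S$-linear, while $G$ carries $p$ to $s(p)$.

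For $Z\in\KC$, the terms of the complex $Z\cdot A=\HOM(-,Z\,-)$ are projective on each side. So $G(Z\cdot A)$ and $G'(Z\cdot A)$ are both given by the complex with terms $C(X,Z^iY)$. We obtain an automorphism $\sigma=G^{-1}G'$ of $\Hom_\DC(A,Z\cdot A)=\Hom(\LB,Z)$, which is natural in $Z$, is $s$-semilinear, and fixes $\varepsilon$. By the Yoneda lemma it comes from an automorphism of $\LB$. Let $\sigma_s$ be the dual automorphism of $\QB$. It remains to prove \eqref{eq:sigma}.

A morphism $\eta\colon A\to Z\cdot A$ induces a map $\eta_Y\colon Y\to ZY$ for every complex $Y$. Using a resolution of $A$, this is represented by a triangular matrix with diagonal entries $\eta_{Y^i}$. Evaluating the equation $G(\sigma\eta)=G'(\eta)$ on $X\in\SBim$ gives
\[
(\sigma\eta)_X\ot F=\eta_{XF}.
\]
Now close up the strand $F$ with a cup and a cap. This partial trace is the alternating sum of the partial traces of the diagonal entries. The circle labelled $F$ equals $0-1$ by \eqref{eq:circle}, so
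\[
-(\sigma\eta)_X=\operatorname{tr}_{B_s}(\eta_{XB_s})-\eta_X .
\]
Take $Z=\LB$, let $\eta$ correspond to the identity of $\LB$, and dualize. The result is \eqref{eq:sigma}.
\end{proof}

Since $\gamma$ spans $\Hom(\QB,\FT)$, there are scalars $\chi_s$ with $\gamma\sigma_s=\chi_s\gamma$.

\subsection{Evaluation on a cell}

Fix a cell $\la$ and a distinguished involution $d\in\la$. For $Z\in\KC$ put
\[
\Fib(Z)=h_d(ZB_d).
\]
This functor kills chain maps with components in $I_{<\la}$, and $\Fib(\one)=\RR$. By Proposition \ref{prop:conj} and Theorem \ref{thm:sharp}, there are isomorphisms
\begin{equation}\label{eq:fibFT}
\Fib(\FT\,Z)\cong\Fib(Z\,\FT)\cong\Fib(\Sigma_\la Z),
\end{equation}
natural in $Z$. Let $N$ be the part of $\Fib(\QB)$ in homological degree $0$ and shift $-2r$. For $f\in R_r$, $g\in S_c$ and $n\in N$, define
\[
t(f)=\Fib(f\circ u)(1)\in N,\qquad\ip{n,g}=\Fib(\gamma\circ g)(n)\in\Fib(\FT)\cong\RR .
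\]
The map $\alpha(fg)$ has source $\Sigma_\la$, and up to normalization
\begin{equation}\label{eq:pair}
e_\la(\alpha(fg))=\ip{t(f),g}.
\end{equation}
Proposition \ref{prop:sigma} gives
\begin{equation}\label{eq:equiv}
t(sf)=\sigma_st(f),\qquad\ip{\sigma_sn,sg}=\chi_s\ip{n,g}.
\end{equation}

\begin{lemma}\label{lem:corner}
The operators $\sigma_s$ define an action of $W$ on $N$, and $N$ embeds in the dual of the right cell module of $d$.
\end{lemma}

\begin{proof}
We work modulo $I_{<\la}$. Let $J=\bigoplus B_{d'}(-r)$, summed over the distinguished involutions $d'\in\la$, and let $\xi\colon J\to\one$ be the sum of the dots. By (C3), the part of $\Fib(J)$ in shift $-2r$ is $\RR$. For $w\in\la$, composition with $\xi$ is a bijection
\[
\Hom(B_wB_w^\vee,J)\to\Hom(B_wB_w^\vee,\one),
\]
by \eqref{eq:mixed}, (C2) and (C4). So for any $X\in\SBim_{\le\la}$ there is a map $\kappa_X\colon XX^\vee\to J$ with $\xi\kappa_X=\capp_X$. Once $X$ is decomposed into indecomposables, $\kappa_X$ is uniquely determined on the diagonal blocks. For $n\in N$, the number
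\[
\phi_n(X)=\Fib(\kappa_X\pi_X)(n)
\]
is therefore independent of the choice of $\kappa_X$. It is additive in $X$, unchanged by shifts, and zero on lower cells. The map $\kappa_X\circ(X\ot\capp_{B_s}\ot X^\vee)$ is a valid choice for $\kappa_{XB_s}$. So \eqref{eq:sigma} gives
\[
\phi_{\sigma_sn}(X)=\phi_n(X)-\phi_n(XB_s).
\]
By \eqref{eq:sp}, the map $n\mapsto\phi_n$ intertwines $\sigma_s$ with $s$.

Since $\QB$ starts in degree $0$, the space $N$ embeds in $\bigoplus_wm_d(B_wB_w^\vee B_d)_{-2r}$. Applying (C2) twice to $B_w(B_w^\vee B_d)$ shows that the term for $w$ vanishes unless $w\sim_Rd$. So $\phi_n$ is supported on the right cell of $d$. If $w\sim_Rd$, then by (C3) this term is a line, coming from the summand $B_d(-r)$ of $B_wB_w^\vee$. That summand is the only one on which $\kappa_{B_w}$ can be nonzero, and $\kappa_{B_w}\ne0$ by the zigzag identity for $\capp_{B_w}$. Hence $\Fib(\kappa_{B_w})$ is nonzero on this line, and $n\mapsto\phi_n$ is injective.
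\end{proof}

\begin{lemma}\label{lem:t}
The map $t\colon R_r\to N$ is nonzero.
\end{lemma}

\begin{proof}
As in the last proof, modulo $I_{<\la}$ we have $\cupp_{B_d}=\kappa'\xi'$, where $\xi'\colon\one\to B_d(r)$ is a dot and $\kappa'$ is the inclusion of a summand $B_d(r)$ in $B_dB_d$. The map $\cupp_{B_d}\ot B_d$ is split injective, so $\Fib(\xi')\ne0$. Let $\kappa$ be the projection of $B_dB_d$ onto $B_d(-r)$. Then $\kappa\rho^r\kappa'$ is invertible by \eqref{eq:HL}, and
\[
\Fib(\kappa\circ\pi_{B_d}\circ\rho^r\circ u)=\Fib(\kappa\rho^r\kappa')\circ\Fib(\xi')\ne0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:pairing}
The pairing $N\times S_c\to\RR$ is nonzero.
\end{lemma}

\begin{proof}
Take $X$ and $g$ as in Proposition \ref{prop:mono}. The functor $-\ot_A^LX\colon\DC\to\Kbar$ sends $P_{U,U'}$ to $U\ot_\RR\HOM_{\Kbar}(U',X)$. The same formula defines a functor from projective $A\ot_\RR A^{\mathrm{op}}$-modules to complexes over $\SBim$. It carries $z_i$ to $x_i$, because $V$ acts by zero on Hom complexes in $\Kbar$. By (O), our functor is $S$-linear. It sends $B_d\cdot A$ to $B_dX$, so $g$ is nonzero on $B_d\cdot A$.

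By adjunction, $g$ followed by the unit $A\to B_dB_d\cdot A$ is nonzero. By \eqref{eq:mul}, this says that $\cupp_{B_d}\circ\varepsilon g\ne0$. Equivalently, the map
\[
\varepsilon g\ot B_d\colon\LB B_d\to B_d(-2c)[2c]
\]
is nonzero in $\KC$.

By Lemma \ref{lem:dev2}, $\LB$ is an iterated extension of the complexes $\nabla_wF_w^{-1}$, which are products of the $F_s^{-1}$. So the minimal complex of $\LB B_d$ lies in perverse degrees $\le0$, and its summands in degree $-2c$ have shift $\ge-2c$. By \eqref{eq:mixed}, our nonzero map must be invertible on some summand $B_d(-2c)$. Thus $\Fib(\varepsilon g)\ne0$. Proposition \ref{prop:serre} and \eqref{eq:fibFT} now give $\Fib(\gamma g)\ne0$. For degree reasons, $\Fib(\gamma g)$ vanishes on every graded piece of $\Fib(\QB)$ other than $N$.
\end{proof}

\subsection{The eigenmap theorem}

Together with Proposition \ref{prop:no}, the following proves Theorem \ref{thm:eigen}.

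\begin{theorem}\label{thm:yes}
If $\la$ is ordinary, there are $f\in R_r$ and $g\in S_c$ such that $\alpha_\la=\alpha(fg)$ is a $\la$-equivalence, represented by a chain map with components in $I_{\le\la}$.
\end{theorem}

\begin{proof}
First consider the cell $\{w_0\}$. There $c=0$, and $\sigma_s$ acts on $N$ by $-1$ by Lemma \ref{lem:corner}. Lemma \ref{lem:pairing} and \eqref{eq:equiv} force $\chi_s=-1$. These scalars do not depend on the cell.

Now return to $\la$. By Lemma \ref{lem:corner} and (S2), all constituents of $N$ lie in $\Irr_\la$, and $E_\la$ occurs at most once. The image of $t$ is a nonzero quotient of $R_r$. By (S2), it is the unique copy of $E_\la$ in $N$.

By Lemma \ref{lem:pairing}, some irreducible $E\subset N$ pairs nontrivially with $S_c$. By \eqref{eq:equiv}, $E\ot\sgn$ occurs in $S_c\cong R_c$. It belongs to $\Irr_{w_0\la}$, and $\rb(w_0\la)=c$, so $E\ot\sgn\cong E_{w_0\la}$. Since $\la$ is ordinary, this means that $E\cong E_\la$. Hence $E$ is the image of $t$, and \eqref{eq:pair} is nonzero for some $g\in S_c$ and some $f$ in the $E_\la$-isotypic part of $R_r$.

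By (S1), $f$ is a linear combination of the polynomials $b_w\cdot f$ with $w\in\la$. By \eqref{eq:circle}, it lies in $I_{\le\la}$ as an endomorphism of $\one$. The same then holds for middle multiplication by $f$ on $\QB$, and so for $\alpha(fg)$.
\end{proof}

\section{Diagonalization}\label{sec:diag}

We now prove Theorem \ref{thm:main}. We construct the idempotents before choosing the eigenmaps, so cells with equal eigenvalues cause no difficulty. We use freely that a bounded above bicomplex with contractible rows has contractible total complex.

\subsection{The idempotents}

We define $\PB_\la$ by induction on $\la$. At the same time we define, for each order ideal $\Lambda$ of cells, a twisted complex $\UB_\Lambda$ with underlying object $\one\oplus\bigoplus_{\mu\in\Lambda}\PB_\mu[1]$.

Suppose that $\UB_{<\la}$ is given. Choose $\PB_\la\in\KC^-(\SBim_{\le\la})$ with a chain map $\PB_\la\to\UB_{<\la}$ which is a quasi-isomorphism on $\HOM(B,-)$ for all $B\in\SBim_{\le\la}$. This amounts to taking a projective resolution over the noetherian endomorphism ring of the sum of the $B_w$ in cells $\le\la$. The components of this map define the twisted differential out of $\PB_\la[1]$. Thus $\UB_{\le\la}$ is its cone, and $\HOM(B,\UB_{\le\la})$ is acyclic for $B\in\SBim_{\le\la}$.

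\begin{lemma}\label{lem:kill}
If $B$ is in a cell $\not\ge\la$, then $B\PB_\la\simeq0\simeq\PB_\la B$.
\end{lemma}

\begin{proof}
Let $B'$ be in a cell $\mu<\la$. The quotient $\UB_{<\la}/\UB_{\le\mu}$ is built from the $\PB_\nu$ with $\nu<\la$ and $\nu\not\le\mu$. By induction, $\HOM(B',\PB_\nu)\cong\HOM(\one,B'^\vee\PB_\nu)$ is acyclic for these $\nu$. So $\HOM(B',\UB_{<\la})$ is acyclic, and hence so is $\HOM(B',\PB_\la)$. As $\SBim_{<\la}$ is a tensor ideal, adjunction shows that $\HOM(B',B\PB_\la)$ is acyclic for all $B'\in\SBim_{<\la}$. But $B\PB_\la$ is itself a bounded above complex over $\SBim_{<\la}$, so it is contractible. The same argument applies to $\PB_\la B$.
\end{proof}

If $\Lambda$ is the set of all cells, the same reasoning shows that $\HOM(B,\UB_\Lambda)$ is acyclic for every $B$. So $\UB_\Lambda\simeq0$, that is,
\begin{equation}\label{eq:decomp}
\one\simeq\bigoplus_\la\PB_\la\qquad\text{with twisted differential}.
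\end{equation}
If $\la\ne\mu$, then $\la\not\le\mu$ or $\mu\not\le\la$. In either case Lemma \ref{lem:kill} gives $\PB_\la X\PB_\mu\simeq0$ for all $X\in\KC^-(\SBim)$. By \eqref{eq:decomp},
\begin{equation}\label{eq:central}
\PB_\la X\simeq\PB_\la X\PB_\la\simeq X\PB_\la .
\end{equation}
So the $\PB_\la$ are orthogonal idempotents which commute with every complex. If $\PB_\la$ were contractible, then tensoring \eqref{eq:decomp} with $B_w$, for $w\in\la$, would place $B_w$ in cells $<\la$. So $\PB_\la\not\simeq0$. This proves the opening assertions of Theorem \ref{thm:main}.

\subsection{Proof of Theorem \ref{thm:main}(1)}

All cells are ordinary, so we may take the maps $\alpha_\la$ of Theorem \ref{thm:yes}. For $B\in\SBim_{\le\la}$, the complex $\Cone(\alpha_\la)B$ is equivalent to one in cells $<\la$, so it is killed by $\PB_\la$. Hence $\PB_\la\Cone(\alpha_\la)\PB_\la\simeq0$. By \eqref{eq:central}, we have a diagonalization.

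We prove (a). If $\PB_\la M\simeq M$, then clearly $\Cone(\alpha_\la)M\simeq0$. Conversely, suppose that $\alpha_\la\ot M$ is invertible. By \eqref{eq:decomp}, it suffices to show that $\PB_\mu M\simeq0$ for $\mu\ne\la$.

Suppose first that $\cb(\mu)\ne\cb(\la)$. We have $\Sigma_\la\PB_\mu M\simeq\PB_\mu\FT\,M\simeq\Sigma_\mu\PB_\mu M$. So the bounded above complex $\PB_\mu M$ is equivalent to complexes supported in arbitrarily negative degrees, and is contractible.

Suppose instead that $\cb(\mu)=\cb(\la)=c$. Then $\la$ and $\mu$ are incomparable, by (C1). Let $B\in\SBim_{\le\mu}$. By Proposition \ref{prop:conj} and Theorem \ref{thm:sharp}, the minimal complex of $B\,\FT$ lives in degrees $\le2c$. The map $B\ot\alpha_\la$ to this complex has a single component, in degree $2c$. That component factors through $BY$ for some $Y\in\SBim_{\le\la}$, and $BY$ lies in cells $<\mu$. Since there is nothing in degree $2c+1$, this is a factorization of chain maps. Hence $\PB_\mu\ot B\ot\alpha_\la=0$. This map becomes invertible on tensoring with $M$, so $\PB_\mu BM\simeq0$. Letting $B$ run over the terms of $\PB_\mu$, we get $\PB_\mu M\simeq\PB_\mu\PB_\mu M\simeq0$.

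For (b), suppose that $\Sigma_\mu=\Sigma_\la$ with $\mu\ne\la$. Then the two cells are incomparable, so $\alpha_\la\ot B_w$ lies in $I_{<\mu}$ for $w\in\mu$. It is therefore zero in $\KC_\mu$.

For (c), the product of all the cones, in any order, kills each $\PB_\mu$ by \eqref{eq:central}. So it is contractible by \eqref{eq:decomp}. If $\Cone(\alpha_\mu)$ is omitted, then the product acts nontrivially on $\KC_\mu$, by (b) and Lemma \ref{lem:nonzero}. \qed

\subsection{Proof of Theorem \ref{thm:main}(2)}

Let $\la$ be an exceptional cell. By Proposition \ref{prop:no} and Lemma \ref{lem:nonzero}, any product of cones of maps from scalar objects to $\FT$ acts nontrivially on $\KC_\la$, and so is not contractible.

Suppose that $\{(\PB_i,\alpha_i)\}$ were a diagonalization. For $i\ne j$ we would have $\PB_i\FT\,\PB_j\simeq0$, and hence $\PB_i\Cone(\alpha_k)\PB_j\simeq0$ for all $k$. As in \eqref{eq:central}, each cone would commute with each $\PB_i$. The product of the cones would then kill every $\PB_i$, and would be contractible. This is a contradiction. \qed

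\section{Examples}\label{sec:ex}

Since $\chi_s=-1$, we have $\alpha(sp)=-\alpha(p)$. So $\alpha(p)$ depends only on the alternating part of $p$, and this often identifies the eigenmaps.

\begin{example}
The middle cell of a dihedral group has $\rb=\cb=1$. The alternating polynomials of bidegree $(1,1)$ are spanned by $x_1y_2-x_2y_1$. So $\alpha(x_1y_2-x_2y_1)$ is an equivalence for this cell.
\end{example}

\begin{example}
Let $W=S_n$, with the usual coordinates, and identify cells with partitions. Let $\Delta_\la=\det(x_i^ay_i^b)$, where $1\le i\le n$ and $(a,b)$ runs over the row and column numbers of the boxes of $\la$, counted from zero. The representation $E_\la$ occurs once in $R_{\rb(\la)}$, and $E_\la\ot\sgn$ occurs once in $S_{\cb(\la)}$, both as spans of Specht polynomials. Laplace expansion shows that $\Delta_\la$ lies in their tensor product, so it spans the alternating line there. By the proof of Theorem \ref{thm:yes}, the maps $\alpha(\Delta_\la)$ give a tight diagonalization. In particular they distinguish $(3,1,1,1)$ from $(2,2,2)$, although these partitions have the same scalar object.
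\end{example}

\begin{example}
The smallest counterexample is $H_3$. Its seven cells have
\[
(\rb,\cb)=(0,15),\ (1,6),\ (2,5),\ (3,3),\ (5,2),\ (6,1),\ (15,0).
\]
Here $w_0=-1$ has sign $-1$, so every homogeneous alternating polynomial has odd total degree. The six cells with $\rb+\cb$ odd have eigenmaps. On the remaining cell $\FT\,B_w\cong B_w[-6]$ modulo lower cells, but no map $\one[-6]\to\FT$ induces such an isomorphism.
\end{example}

\end{document}
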